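\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\db}{\bar\partial}
\newcommand{\MM}{\mathcal M}
\newcommand{\WW}{\mathcal W}
\newcommand{\mm}{\mathfrak m}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\title[Degree one rigidity and non-unique bubbles]{Degree one rigidity and non-unique bubbles for the two-dimensional harmonic map flow into $S^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

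\begin{document}

\begin{abstract}
We consider an arbitrary interior finite time singularity of the harmonic map flow from a surface into $S^2$. We prove that the energy leaves every small scale in the form of one bubble of degree $\pm1$, any remaining energy being concentrated at its center. Nothing is assumed about symmetry, the number or orientation of the bubbles, or the speed of concentration. In particular, single bubble blow-up of higher degree does not exist. We also show that the rate and the orientation angle are not rigid. For smooth time-dependent boundary values we construct solutions that concentrate faster than every power of $T-t$, and whose bubble depends on the sequence of times.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\Omega$ be a domain in $\R^2$ or in a Riemannian surface. In isothermal coordinates, the harmonic map flow for $u:\Omega\times[0,T)\to S^2$ is the system
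\begin{equation}\label{flow}
\sigma(x)\,u_t=\tau(u):=\Delta u+|\nabla u|^2u,
\end{equation}
where $\sigma$ is the conformal factor. It is the gradient flow of the energy $\int e(u)$, $e(u)=\frac12|\nabla u|^2$. In this paper $T$ is finite, and solutions are smooth for $t<T$ and have bounded energy. No boundary condition is imposed.

By the work of Struwe \cite{St}, such a solution stays smooth up to time $T$ outside a locally finite subset of $\Omega$. Near a point $q$ of that set, the energy identity \cite{Q,DT} gives an integer $m\ge1$ with
\begin{equation}\label{conc}
e(u(\cdot,t))\rightharpoonup e(u(\cdot,T))+4\pi m\,\delta_q\quad\text{as }t\uparrow T .
\end{equation}
The lost energy is carried by \emph{bubbles}, rescaled harmonic maps $\R^2\to S^2$. These are rational functions of $z$ or of $\bar z$, and one of degree $\pm d$ has energy $4\pi d$. Up to translations, dilations and $O(3)$, the only one of degree $\pm1$ is
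\[
W(x)=\frac1{1+|x|^2}\begin{pmatrix}2x\\ |x|^2-1\end{pmatrix}.
\]

Chang, Ding and Ye \cite{CDY} found the first singular solutions. A discrete family of blow-up rates, powers of $T-t$ up to logarithms, was predicted in \cite{BHK} and realized by Rapha\"el and Schweyer \cite{RS1,RS2}. D\'avila, del Pino and Wei \cite{DPW} constructed singularities without symmetry. In all these examples the profile is $W$. Two expectations about general singularities are put forward in \cite{DPW}: that blow-up of higher degree is essentially absent, and that the bubbles do not depend on the sequence of times along which they are extracted.

The evidence for the first comes from $d$-equivariant maps. After the results of \cite{GGT,GNT} near harmonic maps, finite time blow-up in the $d$-corotational class was excluded by Kim and Merle \cite{KM} for $d\ge3$, by Jeong and Kim \cite{JK} for $d=2$, and by Samuelian \cite{Sa} in the disk. The equivariant bubbles are very special, since they decay like $|x|^{-d}$. A general rational map decays like $|x|^{-1}$, as $W$ does, and it can change shape and split. Without symmetry, it is known that bubbles can be extracted along every sequence of times \cite{JLS} and that $u(\cdot,T)$ is continuous \cite{W2}, see also \cite{RWW}. There are bounds for the rate when the flow is almost holomorphic \cite{SW,HLS}. These results do not restrict the degree of the bubbles.

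\medskip
To state our first result, take coordinates with $q=0$ and $\sigma(0)=1$, and a small disk $B$ around $q$ whose closure contains no other singular point. For $t$ close to $T$ we define the \emph{scale of the singularity} $\la(t)$ by
\begin{equation}\label{scale}
\int_B\frac{\la(t)^2}{\la(t)^2+|x|^2}\,e(u(x,t))\,dx=4\pi m-2\pi .
\end{equation}
The function $\la$ is positive and continuous, and $\la(t)\to0$. For the map $W(x/\la)$ on $\R^2$ this formula returns $\la$. We call a sequence $t_k\uparrow T$ \emph{leading} if
\[
\sup_{t_k\le t<T}\la(t)=O(\la(t_k)).
\]
For any $\rho_k\downarrow0$, the last times at which $\la=\rho_k$ form a leading sequence. If $\la$ is comparable to a monotone function, all sequences are leading.

\begin{theorem}\label{teo1}
Let $(q,T)$ be any interior singular point of a solution of \eqref{flow}. Every leading sequence has a subsequence along which, for some $Q\in O(3)$, the maps $u_k(y)=u(q+\la(t_k)y,t_k)$ satisfy
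\[
u_k\to QW\ \text{ in }C^\infty_{loc}(\R^2\setminus\{0\}),\qquad e(u_k)\rightharpoonup e(W)+4\pi(m-1)\delta_0 .
\]
\end{theorem}

Thus a singularity cannot be produced by the shrinking of a map of higher degree, nor by the collision of bubbles lying side by side, whatever their orientations. We call $(q,T)$ a \emph{single bubble singularity} if every sequence $t_k\uparrow T$ has a subsequence along which suitable translations and dilations of $u(\cdot,t_k)$ near $q$ converge to one harmonic map of energy $4\pi m$.

\begin{corollary}\label{cor1}
Every single bubble singularity has $m=1$.
\end{corollary}

A finite symmetry now suffices for regularity. Let $Q_\omega$ denote the rotation by the angle $\omega$ around $\mathbf e_3$.

\begin{corollary}\label{cor2}
Suppose that $u(e^{2\pi i/N}x,t)=Q_{2\pi d/N}\,u(x,t)$ with $d\not\equiv\pm1 \pmod N$. Then $u$ has no finite time singularity at $x=0$. On the round sphere, every smooth initial map with this symmetry and energy less than $4\pi N$ gives a global smooth flow.
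\end{corollary}

Taking $N$ large we recover the absence of blow-up in the $d$-equivariant class for every $d\ge2$.

Theorem \ref{teo1} requires no lower bound for $\la(t)$, and most of our work goes into concentration that is faster than every power of $T-t$. The next result shows that such singularities do occur, and that passing to a subsequence in Theorem \ref{teo1} is necessary.

\begin{theorem}\label{teo2}
Let $a>1$. Let $\Phi_1,\Phi_2$ be holomorphic in a sector $\{|\arg\delta|<c,\ |\delta|<c\}$ and real for $\delta>0$, with $|\Phi_1|+|\Phi_2|\le C|\delta|^{-a}$ and $\Phi_1(\delta)\ge c\delta^{-a}$ for $\delta>0$. Set
\[
\mu(t)=e^{-\Phi_1(T-t)},\qquad \omega(t)=\Phi_2(T-t).
\]
For small $T$ there is a solution of \eqref{flow}, with $\sigma=1$, in the closed unit disk $\bar B_1$ such that
\[
u(x,t)-Q_{\omega(t)}W\Big(\frac{x}{\mu(t)}\Big)\to0\quad\text{as }t\uparrow T,
\]
uniformly and in $H^1$. It is smooth in $(\bar B_1\setminus\{0\})\times[0,T]$, and its boundary values tend to $\mathbf e_3$ in every $C^k$ norm as $T\to0$.
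\end{theorem}

For instance, $\mu=e^{-1/(T-t)^2}$ and $\omega=\log(T-t)$ are allowed. Then every map $Q_\omega W$ is the bubble along some sequence of times. So the second expectation above, and the quantization of rates, both fail for the Dirichlet problem with smooth time-dependent data. Non-unique bubbles were found by Topping \cite{T2} for a specially built non-analytic target. To our knowledge, no example was known for $S^2$.

\medskip
Two questions remain open. Theorem \ref{teo1} does not describe the bubbles hidden at the center when $m\ge2$, nor the times at which $\la$ is much smaller than it is later on. Theorem \ref{teo2} does not decide what happens on closed surfaces or for fixed boundary values.

Several ideas come from earlier work. The splitting of the gradient into holomorphic and antiholomorphic parts, and the use of the Hopf differential to show that they repel each other, are due to Topping \cite{T1}. Lemma \ref{loj} is a local relative of the \L ojasiewicz inequality of Waldron \cite{W1}. The Jacobian structure used in \S\ref{secvir} is the one behind the correspondence between harmonic maps and constant mean curvature surfaces, see \cite{H}. For holomorphic maps, our virial functional is essentially a combination of two conserved quantities of the Landau--Lifshitz equation \cite{PT}. Theorem \ref{teo2} adapts the classical sideways construction of Holmgren and Tychonoff for the heat equation, as used in control theory in \cite{LMR}.

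\section{The virial functional and the scheme of the proof}

We fix a smooth radial cut-off $\chi$, equal to $1$ in $B_1$ and supported in $B_2$, and write $\chi_\rho=\chi(\cdot/\rho)$. For a map $u$ and a unit vector $n$ let
\[
\mm(u,n)=|x|^2e(u)-x\cdot\nabla(u\cdot n).
\]
Let $U$ be the stereographic coordinate of $u$ that vanishes at $n$. That is, $u=(2U,1-|U|^2)/(1+|U|^2)$ in a positive orthonormal frame with third vector $n$. With $z=x_1+ix_2$,
\begin{equation}\label{dens}
\mm(u,n)=\frac{4}{(1+|U|^2)^2}\Big(|z|^2\big(|U_z|^2+|U_{\bar z}|^2\big)+\Re(\bar U\,x\cdot\nabla U)\Big).
\end{equation}
The following fact singles out $W$ among all harmonic maps.

\begin{lemma}\label{pos}
Let $H:\R^2\to S^2$ be harmonic with finite energy. Then
\[
\MM(H)=\lim_{\Theta\to\infty}\int\chi_\Theta\,\mm(H,H(\infty))
\]
exists and is nonnegative. It vanishes only if $H$ is constant or $H=QW(\cdot/c)$ with $Q\in O(3)$, $c>0$.
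\end{lemma}

\begin{proof}
After a reflection, $U$ is a rational function of $z$ with $U(\infty)=0$, which we may assume nonconstant. Let $k=zU$ and
\[
\Gamma(s)=4\log(1+1/s)-4/(1+s)>0 .
\]
Since $s\Gamma'(s)=-4(1+s)^{-2}$, formula \eqref{dens} gives
\[
\mm=\frac{4\Re(zU'\,\overline{k'})}{(1+|U|^2)^2}=\Gamma(|U|^2)|k'|^2-\Re\,\partial_z\big(\Gamma(|U|^2)\,k\,\overline{k'}\big).
\]
The function $\Gamma k\overline{k'}$ tends to $0$ at the zeros and poles of $U$, and is $O(|z|^{-2}\log|z|)$ at infinity. Hence $\MM(H)=\int\Gamma(|U|^2)|k'|^2$, which vanishes only if $zU$ is constant.
\end{proof}

We will show that this quantity is almost conserved. The reason, which is only a guide, is as follows. The bubbles move in a space of rational maps, whose $L^2$ metric is K\"ahler \cite{Sp}. At main order the rest of the solution acts on them through the coefficient $p$ in $U=p/z+\cdots$. They follow the gradient of the real part of a holomorphic function, which is also a Hamiltonian vector field. The rotations $U\mapsto e^{i\alpha}U(e^{i\alpha}z)$ preserve $p$, and $\MM$ is their moment map.

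For the precise statement, we fix an energy bound $E_0$ and bounds for $\sigma$ in every $C^k$, with $\frac12\le\sigma\le2$ and $\sigma(0)=1$. We then fix a small $\eta_0$. Constants in $\les$ and $O(\cdot)$ depend only on these data, and $\La>0$ is always sufficiently small. A smooth solution in $\bar B_2\times[0,t_1]$, $1\le t_1\le3$, is \emph{$\La$-admissible} if
\begin{equation}\label{adm}
\sup_t\int_{B_2}e(u)\le E_0,\qquad \sup_t\int_{B_2\setminus B_{\eta_0\La}}e(u)\le\eta_0^2,\qquad \iint|u_t|^2\le\eta_0^2,
\end{equation}
and one of the following holds at time $t_1$:
\begin{itemize}
\item[(a)] $t_1\ge2$ and $\|u_t\|_{L^2(B_1)}\le1$;
\item[(b)] $\int_{B_{\La^2}}e(u)\ge4\pi m-\La^2$ and $\int_{B_1}e(u)\le4\pi m+1$ for an integer $m$.
\end{itemize}
Nothing is assumed about the shape of $u$ in $B_\La$. We compare $u$ with an \emph{outer solution} that has no bubbles.

\begin{prop}\label{outer}
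Let $u$ be $\La$-admissible. There is a solution $v$ of \eqref{flow} in $\bar B_1\times[\frac14,t_1]$, equal to $u$ on $\partial B_1$, such that $|\nabla^kv|\le C_k\eta_0$ for $k\ge1$, and $w=u-v$ satisfies
\begin{equation}\label{w}
|w|+|x||\nabla w|\le C\eta_0\La/|x|\quad\text{for }|x|\ge\La/4 .
\end{equation}
The constants do not depend on $\eta_0$.
\end{prop}

We set
\[
n(t)=v(0,t),\qquad \kappa=\sup_t\|\nabla v(\cdot,t)\|_{C^2(\bar B_1)},\qquad D(t)=\La+\|w_t\|_{L^2(B_1)},
\]
\[
M_\Theta(t)=\La^{-2}\int\chi_{\Theta\La}\,\mm(u(\cdot,t),n(t)).
\]

\begin{prop}\label{main}
There is $\theta\in(0,\frac1{100}]$ such that, with $R=\La^{-\theta}$, every $\La$-admissible solution satisfies for $t,t'\in[\frac12,t_1]$
\begin{align}
|M_\Theta(t)-M_{\Theta'}(t)|&\les\Theta^{-1}\qquad(2\le\Theta\le\Theta'\le2R),\label{tail}\\
|M_R(t)-M_R(t')|&\les\kappa^{1/2}+R^{-1/8}.\label{cons}
\end{align}
If $\kappa\le K\La$, then moreover
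\begin{equation}\label{quiet}
\int_{1/2}^1D^2\,dt\le C_K\La^2 .
\end{equation}
\end{prop}

It is essential that no factor $\log\La$ multiplies $\kappa^{1/2}$ in \eqref{cons}, because we have no lower bound for $\La$.

In \S\ref{secchi} we collect identities for the two parts of the gradient. In \S\ref{secfix} we describe the solution at a fixed time, and in \S\ref{secdis} we bound $D$. Proposition \ref{main} is proved in \S\ref{secvir}, Theorem \ref{teo1} in \S\ref{secpro} and Theorem \ref{teo2} in \S\ref{secfast}. Proposition \ref{outer} is proved in the appendix.

\section{The holomorphic and antiholomorphic parts of the gradient}\label{secchi}

We write $\db=\partial_{\bar z}$ and extend the dot and cross products bilinearly to $\C^3$. For a smooth map $u$ into $S^2$ let
\[
a_\pm=u_z\mp i\,u\times u_z,\qquad\phi=u_z\cdot u_z,\qquad J=u\cdot(u_{x_1}\times u_{x_2}).
\]
Direct computations, using $u_{\bar z}\times u_z=-\frac i2Ju$, give
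\begin{gather}
u\times a_\pm=\pm ia_\pm,\quad|a_\pm|^2=e\pm J,\quad a_+\cdot a_-=2\phi,\quad|a_+||a_-|=2|\phi|,\label{alg}\\
\db\phi=\tfrac12\tau\cdot u_z,\quad \db a_\pm=\tfrac14(\tau\mp iu\times\tau)-\tfrac12|a_\pm|^2u,\quad|a_\pm|^2u=\pm i\,\bar a_\pm\times a_\pm.\label{dif}
\end{gather}
We say that $f\in\C^3$ has type $\pm$ at $p\in S^2$ if $p\times f=\pm if$. Then $f\cdot f=0$. Hence vectors $f,f'$ of the same type at $p,p'$ satisfy
\begin{equation}\label{iso}
|f\cdot f'|\les|f||f'||p-p'|^2 .
\end{equation}
We have $\div(x\chi_\rho)=2\db(\bar z\chi_\rho)$ and $\Im\db a_\pm=O(|\tau|)$. Integrating by parts twice we get
\begin{equation}\label{mom}
\int\div(x\chi_\rho)\,a_\pm=2\,\overline{\int z\,a_\pm\,\db\chi_\rho}+O\Big(\int_{B_{2\rho}}|x||\tau|\Big).
\end{equation}

The next lemma transfers information from an annulus to the region it encloses, regardless of how many bubbles lie there.

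\begin{lemma}\label{sub}
Let $u:\bar B_{16}\to S^2$ be smooth with energy at most $E_0$. Let $a$ be $a_+$ or $a_-$, and $G=\frac12\log(|a|^2+\eta^2)$ with $\eta>0$. Suppose that
\[
\|\tau\|_{L^2}\les\eta\le A,\qquad\|a\|_{L^2(B_{16}\setminus B_2)}\les A,
\]
and that the mean of $G$ over some disk of radius $\frac12$ in $B_3$ is at least $\log A-C$. Then, for a constant $\gamma\in(0,1]$,
\[
\|G-\log A\|_{W^{1,3/2}(B_4)}\les1,\qquad\|a\|_{L^{4/3}(B_4)}\les A^\gamma .
\]
\end{lemma}

\begin{proof}
The vectors of a given type along $u$ form a Hermitian line bundle, whose connection $\nabla$ has curvature $O(e)$. In a unit frame $a$ is a scalar $\alpha$, and $\vartheta=\nabla_{\bar z}\alpha=O(|\tau|)$ by \eqref{dif}. With $N=|\alpha|^2+\eta^2$, we differentiate and commute $\nabla_z$ with $\nabla_{\bar z}$ to find
\[
\partial_z\db\log N=\frac{\eta^2(|\nabla_z\alpha|^2-|\vartheta|^2)}{N^2}+2\Re\,\partial_z\Big(\frac{\vartheta\bar\alpha}N\Big)+O(e).
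\]
So $\Delta G\ge F_1+\div F_2$ with $\|F_1\|_{L^1}+\|F_2\|_{L^2}\les1$. Let $P$ solve $\Delta P=F_1+\div F_2$ with zero boundary values. Then $\|P\|_{W^{1,3/2}}\les1$. Also $\int e^{c|P|}\les1$ for some $c\in(0,1)$, by the inequalities of Brezis--Merle \cite{BM} and Trudinger.

The function $S=G-\log A-P$ is subharmonic, and its positive part is bounded in $L^1(B_{16}\setminus B_2)$. Hence $S\le C$ in $B_{15}$. Since $\sup_{B_3}S\ge-C$, the weak Harnack inequality bounds $S$ in $L^1(B_8)$. This bounds the mass of $\Delta S$ in $B_6$, and then the norm of $S$ in $W^{1,3/2}(B_4)$. Finally $|a|\les Ae^P$, so $\int_{B_4}|a|^c\les A^c$. We interpolate with $\|a\|_{L^2}\les1$.
\end{proof}

\section{Estimates at a fixed time}\label{secfix}

From here to the end of \S\ref{secvir}, $u$ is $\La$-admissible. We put
\[
\ve=\La D\ge\La^2,\qquad L=\log(1/\La),\qquad L_0=\log(2D/\La).
\]
A time is \emph{slow} if $D\le\La^{-1/10}$, and \emph{fast} otherwise.

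Let $U,V$ be the stereographic coordinates of $u,v$ that vanish at $n(t)$, in a frame parallel along $n(t)$. By \eqref{w}, $U$ is small for $|x|\ge\La/4$, and $|U|\les\La/|x|+|x|$ there. We write $U^+=U$, $U^-=\bar U$, so that $a_\pm=2(\partial u/\partial U^\pm)\,U^\pm_z$. The functions
\[
\beta_\pm(t)=V^\pm_z(0,t)=O(\kappa)
\]
have bounded derivatives of all orders. We denote by $\langle g\rangle_\rho$ the $L^4$ mean of $g$ over $\{\rho\le|x|\le2\rho\}\cap B_1$.

\begin{lemma}\label{exp}
At a slow time there are numbers $A_\pm$, with $A=\max A_\pm$, such that
\begin{equation}\label{A}
\ve L+\La|\beta_\pm|\les A_\pm\les1,\qquad A_+A_-\les\ve(1+LA),\qquad\min A_\pm\les\ve^{1/2}.
\end{equation}
There are holomorphic functions $H_\pm$ and a constant $U_0$ such that, for $|z|,\rho\ge2\La$,
\begin{gather}
U^\pm_z=V^\pm_z+H_\pm'+g_\pm,\quad|H_\pm|+|zH_\pm'|\les\frac{\La A_\pm}{|z|},\quad\langle g_\pm\rangle_\rho\les D\log\frac2\rho,\label{e1}\\
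U=V+H_++\bar H_-+U_0+O(|z|DL),\qquad|U_0|\les\ve^{1/2}L.\label{e2}
\end{gather}
Lemma \ref{sub} applies to $u(\La\,\cdot)$ with $\eta=\ve L$ and the numbers $A_\pm$. The function $\phi$ of this rescaled map has norm $O(\ve)$ in $L^{3/2}(B_4)$.
\end{lemma}

\begin{proof}
\emph{The Hopf differential.} By \eqref{w}, $|\phi|\les1$ for $|x|\ge\sqrt\La$. In $B_{4\sqrt\La}$ we use the Cauchy--Pompeiu formula. There $|\db\phi|\les(1+|w_t|)|\nabla u|$, and $|\nabla u|\les\La|x|^{-2}$ for $|x|\ge\La/4$. Thus for $\La\le\rho\le\sqrt\La$
\[
\int_{B_{4\sqrt\La}}\frac{|\db\phi|}{\rho+|x|}+\|\db\phi\|_{L^2(\rho/2<|x|<4\rho)}\les1+\frac D\rho .
\]
So the $L^2$ mean of $\phi$ over $\{\rho<|x|<2\rho\}$ is $O(1+D/\rho)$, and its $L^{3/2}$ mean over $B_{4\La}$ is $O(D/\La)$.

\emph{The exterior region.} With the frame frozen, both $U$ and $V$ solve
\[
\sigma U_t=\Delta U-8\bar UU_zU_{\bar z}/(1+|U|^2),
\]
and $|U_zU_{\bar z}|\les|\phi|$. The difference of the two nonlinear terms is $O((1+|\phi|)\La/|x|)$. For $|x|\le\sqrt\La$ this holds for each term, and for $|x|\ge\sqrt\La$ it follows from \eqref{w}. Hence $Y=U-V$ satisfies $\|\Delta Y\|_{L^2}\les D$ on each dyadic annulus in $\{\La\le|x|\le1\}$. The Cauchy--Pompeiu formula in this region gives
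\[
Y^\pm_z=h_\pm+g_\pm,\qquad\langle g_\pm\rangle_\rho\les D\log(2/\rho)\quad(\rho\ge\La).
\]
Here $h_\pm$ is the integral over $|z|=\La$. It is holomorphic for $|z|>\La$ and vanishes at infinity. Define
\[
A_\pm=\ve L+\La\sup_{|z|\ge2\La}|\beta_\pm+h_\pm|.
\]
The first part of \eqref{A} is clear, and $\langle a_\pm\rangle_\rho\les A_\pm/\La$ for $2\La\le\rho\le8\La$.

\emph{The product.} The supremum above is attained at some $z_0$ with $|z_0|=2\La$. The mean of the subharmonic function $\log(\ve L+\La|\beta_\pm+h_\pm|)$ over $B_{\La/2}(z_0)$ is at least $\log A_\pm$. In that disk $U^\pm_z-\beta_\pm-h_\pm$ is $O(DL)$ in mean. So Lemma \ref{sub} applies as stated. Taking means over $B_4\setminus B_2$ for the rescaled map and using Jensen's inequality,
\[
A_+A_-\les\exp\big(\operatorname{mean}(G_++G_-)\big)\le\operatorname{mean}\big((|a_+|+\eta)(|a_-|+\eta)\big)\les\ve+\ve LA .
\]
This gives the second part of \eqref{A}, which implies the third.

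\emph{The residues.} The coefficients $c_\pm$ of $1/z$ in $h_\pm$ are conjugate, because $\oint dY=0$. Hence $|c_\pm|\les\min A_\pm\les\ve^{1/2}$. At the radius $\rho_*=(\La/D)^{1/2}$ we have $|Y|\les\ve^{1/2}$. Summing oscillations over dyadic annuli, we find $|U|\les A+\ve^{1/2}L$ for $2\La\le|x|\le4\La$.

Say $A_-\le A_+$. Choose a circle in this annulus with $\oint|U^-_z|\les A_-$ and $\oint|g_-|\les\ve L$. By \eqref{dif}, $\Re\oint a_-\,dz=O(\ve)$. The part of $\partial u/\partial U^-$ orthogonal to $n$ is a fixed vector of type $-$ at $n$, up to $O(|U|^2)$. Therefore
\[
\Big|\oint U^-_z\,dz\Big|\les\ve+A_-(A+\ve^{1/2}L)^2\les\ve L,
\]
and $|c_\pm|\les\ve L$. We may thus move $c_\pm/z$ into $g_\pm$ and let $H_\pm$ be the primitive of the rest that vanishes at infinity. This proves \eqref{e1}. Integrating \eqref{e1} gives \eqref{e2}, and we bound $U_0$ by evaluating at $|z|=\rho_*$.
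\end{proof}

We turn to the energy. The equations for $u$ and $v$ give
\begin{equation}\label{noether}
\div(w\times\nabla w)=\sigma\,w\times w_t+(|\nabla u|^2-|\nabla v|^2)\,v\times u .
\end{equation}
Let $X_0=\frac12\int_{B_1}|\nabla w|^2$ and $\Upsilon=v\times v_t$. Multiply the equation for $w$ by $w_t$. Using $u\cdot w_t=-w\cdot v_t=-(v\times u)\cdot\Upsilon$ and $v\cdot w_t=-w\cdot u_t$, and then \eqref{noether}, we obtain
\begin{equation}\label{en}
X_0'+\int\sigma|w_t|^2=\WW:=\int(w\times\partial_jw)\cdot\partial_j\Upsilon+\sigma(w\times w_t)\cdot\Upsilon+|\nabla v|^2w\cdot w_t .
\end{equation}
By \eqref{w} we have $|x||w|\les\La$, $\int|w||\nabla w|\les\La$ and $\|w\|_{L^2}\les\La L$. So at all times
\begin{equation}\label{crude}
|\WW|\les\kappa(\La+\ve L).
\end{equation}

\begin{lemma}\label{loj}
At a slow time let $L_1=L_0+LA\les L$. Then
\begin{align}
|\WW|&\les\La\big(A_+|\beta_-'|+A_-|\beta_+'|\big)+\ve L_1^2,\label{work}\\
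\dist(X_0,4\pi\Z)&\les\ve L_0^2+\min(\kappa\La,\ve L_1^2).\label{quant}
\end{align}
\end{lemma}

\begin{proof}
Using \eqref{e1} for $2\La\le|x|\le\rho_*$ and \eqref{w} for $|x|\ge\rho_*$, we get
\[
\|w\|_{L^2}\les\|\nabla w\|_{L^1}\les\La L_1 .
\]
Hence the integrals of $|w|^2$, $|w||w_t|$ and $|x||w||\nabla w|$ are $O(\ve L_1^2)$. From \eqref{mom} with $\rho=4\La$,
\begin{equation}\label{core}
\Big|\int_{B_\rho}a_\pm\Big|\les\La A_\pm\qquad(2\La\le\rho\le4\La).
\end{equation}
Let $f_\pm(x)$ be smooth unit vectors of type $\pm$ at $v(x)$. Since $w\cdot v=-\frac12|w|^2$,
\[
(w\times w_z)\cdot f_\pm=\pm i\,a_\pm\cdot f_\pm+O(|w|^2).
\]
We use \eqref{core} in $B_{2\La}$, and \eqref{iso} and \eqref{e1} outside. This gives the first of the bounds
\begin{equation}\label{q}
\Big|\int(w\times w_z)\cdot f_\pm\Big|\les\La A_\pm+\ve L_1^2,\qquad\Big|\int(w\times w_z)\cdot v\Big|\les\ve L_1^2 .
\end{equation}
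The second follows by testing \eqref{noether} against $x_jv$. Now write $\Upsilon_{\bar z}=c_0v+c_+f_++c_-f_-$. The coefficients are bounded in $C^1$, and $|c_\pm(0)|\les|\beta_\mp'|$. The first term of $\WW$ is $4\Re\int(w\times w_z)\cdot\Upsilon_{\bar z}$, so \eqref{work} follows from \eqref{q}.

For \eqref{quant} we may assume $A_-\le A_+$, so that $A_-\les\ve^{1/2}$. Let $a=a_-$, and let $a^v$ be the same quantity for $v$. We have $e=|a|^2+J$, and the integrals of $J$ for $u$ and $v$ differ by an element of $4\pi\Z$. So modulo $4\pi\Z$
\[
X_0\equiv\int|a-a^v|^2+2\Re\int(a-a^v)\cdot\overline{a^v}+\int\Delta v\cdot w .
\]
Here $a-a^v=w_z+iv\times w_z+iw\times v_z+iw\times w_z$, and $(w_z+iv\times w_z)\cdot\overline{a^v}=2w_z\cdot\overline{a^v}$. When we integrate this term by parts using \eqref{dif}, its tension part cancels that of $\Delta v\cdot w$. Therefore
\[
X_0\equiv\int|a-a^v|^2+2\Re\int i(w\times w_z)\cdot\overline{a^v}+O\Big(\kappa^2\int|w|^2\Big).
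\]
The last two terms are $O(\kappa\La)$. They are also $O(\ve L_1^2)$, by \eqref{q} and \eqref{A}, since $\overline{a^v}$ has type $+$ and $|a^v(0)|\les|\beta_-|$.

Choose $\rho\in(2\La,4\La)$ with $\oint_{\partial B_\rho}|a|\les A_-$. Outside $B_\rho$ we have $|a-a^v|\les|Y^-_z|+\kappa|w|$. Splitting again at $\rho_*$, the integral of $|Y_z^-|^2$ there is $O(A_-^2+\ve L_0^2)$. Inside, \eqref{core} gives $\int_{B_\rho}|a-a^v|^2=\int_{B_\rho}|a|^2+O(\ve)$. It remains to show that
\begin{equation}\label{rest}
\int_{B_\rho}|a|^2\in4\pi\Z+O(\ve).
\end{equation}

We rescale by $\La$. For $0<s<1$ let $\Sigma_s$ be the part of this disk where $G_--G_+>s$. By \eqref{alg}, $|a|^2=-2J+O(|\phi|)$ and $|\nabla u|\les|a|$ in $\Sigma_s$, while $|a|^2\les|\phi|+\eta^2$ where $G_--G_+\le1$. By the coarea formula and Lemma \ref{sub}, there is a regular value $s$ with
\[
\int_{\partial\Sigma_s}|\nabla u|\les A_-+\|\nabla(G_--G_+)\|_{L^{3/2}}\big(\|\phi\|_{L^{3/2}}^{1/2}+\eta\big)\les\ve^{1/2}.
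\]
The loops $u(\partial\Sigma_s)$ can be filled by cones of total area $O(\ve)$. Hence $\int_{\Sigma_s}J\in4\pi\Z+O(\ve)$, and \eqref{rest} follows.
\end{proof}

\section{The dissipation}\label{secdis}

By \eqref{en}, \eqref{crude} and \eqref{adm}, the total variation of $X_0$ is $O(\eta_0^2+\La L)$. Choose $t_0\in[\frac14,\frac13]$ with $D(t_0)\les1$. Let $X$ be $X_0$ minus the multiple of $4\pi$ nearest to $X_0(t_0)$. This multiple is then the nearest one at all times, so \eqref{quant} bounds $|X|$. Thus $|X(t_0)|\les\La L^2$, and the same holds at $t_1$ in case (a). In case (b), $4\pi m-C\La^2\le X_0(t_1)\le4\pi m+2$, so $X(t_1)\ge-C\La^2$. Integrating \eqref{en}, we get on $[\frac13,t_1]$
\begin{equation}\label{first}
\sup|X|+\int D^2\les\La L^2,\qquad\int_{\rm fast}D\les\La^{11/10}L^2 .
\end{equation}
At fast times we have $|X|\les\ve$ and $|\WW|\les\ve L$. There we set $L_1=L\le L_0$.

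We improve \eqref{first} by using that the smooth functions $\beta_\pm$ cannot oscillate too often.

\begin{lemma}\label{path}
For $0<\nu<\frac14$, with constants depending also on $\nu$,
\[
\int_{1/3}^{t_1}D\les\La^{1-\nu}L^3,\qquad\int_{1/3}^{t_1}\big(|\beta_+\beta_-|D\big)^{1/2}\les(\kappa\La)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $\mu\in[\La,1]$. Divide $[\frac13,t_1]$ into $O(\mu^{-\nu})$ pieces of length at most $\mu^\nu$. On each piece, $\beta_\pm$ are within $O(\mu)$ in $C^1$ of Taylor polynomials whose degree depends only on $\nu$. Let $Z$ consist of the endpoints of the pieces and of those real parts of roots that lie in the corresponding piece. Then
\[
\#Z\les\mu^{-\nu},\qquad\dist(t,Z)\,|\beta_\pm'|\les|\beta_\pm|+\mu .
\]
Take a Whitney decomposition of the complement of $Z$ into intervals $I$, with $|I|$ comparable to $\dist(3I,Z)$. On $3I$ we have $|I||\beta_\pm'|\les|\beta_\pm|+\mu$. In particular $|\beta_\pm|+\mu$ varies there by a bounded factor.

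Suppose that $\mu=\La$, or that both $|\beta_\pm|\ge\mu$ on $3I$. Then $\La|I||\beta'_\pm|\les A_\pm$ at slow times. By Lemma \ref{loj} and \eqref{A}, $|X|+|I||\WW|\les\ve L_1^2$ on $3I$. Let $\zeta$ be a cut-off equal to $1$ on $I$ and supported in $3I$. Testing \eqref{en} against $\zeta^3$,
\begin{equation}\label{cacc}
\int\zeta^3D^2\les\frac1{|I|}\int\zeta^2\La DL_1^2 .
\end{equation}

First let $\mu=\La$. Since $L_1\les L$, \eqref{cacc} gives $\int_ID\les\La L^2$. There are $O(\La^{-\nu}L)$ intervals longer than $\La^2$. The others have total length $O(\La^{2-\nu})$, and for them \eqref{first} suffices. This proves the first bound.

Next let $\mu\ge\La^{1/4}$ and $|\beta_\pm|\ge\mu$ on $3I$. At slow times \eqref{A} gives $LA\les DL^2\La^{-1/4}$. If $D\le\La^{1/2}$ this is $O(1)$, and otherwise $L\les L_0$. So at all times in $3I$ we have $L_1^2\les L_0^2\les(D/\La)^{1/4}$. By \eqref{cacc} and H\"older's inequality,
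\[
\int_ID^2\les\La^2|I|^{-5/3},\qquad\int_ID^{1/2}\les\La^{1/2}|I|^{1/3}.
\]
Since $\sum|I|^{1/3}\les\#Z$, the integral of $D^{1/2}$ over $\{\min|\beta_\pm|\ge C\mu\}$ is $O(\La^{1/2}\mu^{-\nu})$ for a large $C$. Summing over dyadic $\mu\ge\La^{1/4}$,
\[
\int(|\beta_+\beta_-|D)^{1/2}\les\kappa^{1/2}\Big(\La^{1/2}\sum_\mu\mu^{1/2-\nu}+\La^{1/8}\Big(\int D\Big)^{1/2}\Big)\les(\kappa\La)^{1/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of \eqref{quiet}]
If $\kappa\le K\La$, then \eqref{crude}, \eqref{quant} and \eqref{first} give $|X|+|\WW|\le C_K\ve L_0^2$ on $[\frac13,t_1]$. Take $\zeta=1$ on $[\frac12,1]$ with $\zeta(\frac13)=0$. In case (a) let $\zeta(t_1)=0$. In case (b) let $\zeta=1$ up to $t_1$, where $X\ge-C\La^2$. Then
\[
\int\zeta^3D^2\le C_K\Big(\La^2+\La^{3/4}\int\zeta^2D^{5/4}\Big),
\]
and we conclude by Young's inequality.
\end{proof}

\section{The virial estimate}\label{secvir}

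We now prove \eqref{tail} and \eqref{cons} with $\theta=\gamma/100$, where $\gamma$ comes from Lemma \ref{sub}. Let $r=R\La$ and $\psi=\div(x\chi_r)$. The function $\psi$ is radial, it is constant in $B_r$, and $\int\psi=0$. From $\partial_te=\div(u_t\cdot\nabla u)-\sigma|u_t|^2$ we get
\begin{equation}\label{vir}
\La^2M_R'=-\int\chi_r|x|^2\sigma|u_t|^2-\int\psi\,u_t\cdot(x\cdot\nabla u+u-n)+n'\cdot\int\psi\,(u-n).
\end{equation}
The same formula holds for the other cut-off radii. Since $\|x\cdot\nabla u+u-n\|_{L^2(B_{4r})}\les\La L$, at fast times $\La^2|M_\Theta'|\les r^2D^2+\La LD$. By \eqref{first},
\begin{equation}\label{fast}
\int_{\rm fast}|M_\Theta'|\,dt\les R^{-1}\qquad(2\le\Theta\le2R).
\end{equation}
At slow times we write $H_\pm=P_\pm/z+O(\La^2A_\pm|z|^{-2})$, with $|P_\pm|\les\La A_\pm$.

\begin{proof}[Proof of \eqref{tail}]
By \eqref{fast} we may replace $t$ by the nearest slow time. For $2\La\le\rho\le4r$, Lemma \ref{exp} gives
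\[
U=P_+/z+\bar P_-/\bar z+E,\qquad\langle E\rangle_\rho+\rho\langle\nabla E\rangle_\rho\les\La^2\rho^{-2}+\La^{1/3}.
\]
For the sum of the first two terms, the parenthesis in \eqref{dens} equals $-2\Re(P_+P_-/z^2)$, which has zero mean on circles. So the annulus of radius $\rho$ contributes $O(\La/\rho+\La^{1/3}R)$ to $M_{\Theta'}-M_\Theta$. We sum over dyadic $\rho\ge\Theta\La$.
\end{proof}

\begin{proof}[Proof of \eqref{cons}]
Fix a slow time, so that $\La^2\le\ve\le\La^{9/10}$. Call a quantity \emph{negligible} if it is $O(\ve R^{-1/4}L^2+\kappa\La^2)$. We will show that
\begin{equation}\label{goal}
\La^2|M_R'|\les\La\big(\ve|\beta_+\beta_-|\big)^{1/2}+\text{negligible}.
\end{equation}
Together with \eqref{fast} and Lemma \ref{path} for $\nu=\theta/10$, this gives \eqref{cons}.

\emph{Step 1: reduction.} We have $\|u_t\|_{L^2(B_{2r})}\les RD$ and $\sigma=1+O(r)$ in $B_{2r}$. So the first term in \eqref{vir} is negligible, and in the second we may replace $u_t$ by $\tau$.

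In the third term, $n'$ is orthogonal to $n$ and $|n'|\les\kappa$. For $|x|\ge2\La$, the part of $u$ orthogonal to $n$ is $2U+O(\La^3|x|^{-3})$. In \eqref{e2}, the terms $H_\pm$ and the linear part of $V$ have zero mean on circles. The constant $U_0$ contributes $O(\La^2)$ because $\int\psi=0$. Hence the third term is $O(\kappa(\La^2+r^4+r^3DL))=O(\kappa\La^2)$.

By \eqref{dif}, $\tau\cdot(x\cdot\nabla u)=4\Re(z\db\phi)$ and $\tau=4\Re\db a_-+2|a_-|^2u$. Also $a_-\cdot(za_+-2n)=8U^-_z(zU)_z(1+|U|^2)^{-2}$. Therefore
\[
\int\psi\,\tau\cdot(x\cdot\nabla u-n)=-16\Re\int\db\psi\,\frac{U^-_z\,(zU)_z}{(1+|U|^2)^2}-2\int\psi\,|a_-|^2\,u\cdot n=:I_1+I_2 .
\]
In Steps 2 and 3 we assume
\begin{equation}\label{weak}
A_-\le\ve^{1/2}R^{1/4}.
\end{equation}

\emph{Step 2: $I_1$ is $O(\La A_-|\beta_+|)$ up to a negligible error.} By Lemma \ref{exp}, in $L^4$ mean on $r\le|x|\le2r$,
\begin{align*}
rU^-_z&=r(\beta_--P_-z^{-2})+O(\ve^{1/2}R^{-7/4}),\\
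(zU)_z&=2\beta_+z+\bar\beta_-\bar z+\bar P_-/\bar z+U_0+O(\ve^{1/2}R^{-7/4}+A_+R^{-2}).
\end{align*}
Note that $P_+$ has dropped out. Both main parts are $O(\kappa r+\ve^{1/2}L)=O(R\ve^{1/2})$. We also have $r\langle U^-_z\rangle_r\les RA_-+\kappa r^2$, and $A_+A_-\les\ve L$. So all products involving an error term are negligible. Since $|U|\les R^{-1}$, so is the effect of replacing the denominator by $1$.

As $\psi$ is radial, only three terms in the product of the main parts survive the angular integration:
\[
|\beta_-|^2\bar z,\qquad-|P_-|^2z^{-2}\bar z^{-1},\qquad-2P_-\beta_+/z .
\]
The first gives zero, since $\int\bar z\,\db\psi=-\int\psi=0$. The second gives $O(A_-^2R^{-2})$, which is negligible. The third gives $O(\La A_-|\beta_+|)$.

\emph{Step 3: $I_2$ is negligible.} Write $a_-=a_0+b$, where $a_0$ is the value at $0$ of $a_-$ for the map $v$. We expand $|a_-|^2u=-i\,\bar a_-\times a_-$. The constant term integrates to zero against $\psi$. The $n$-component of the mixed terms is $O(|\bar a_0\cdot\int\psi a_-|)$. By \eqref{mom} and \eqref{iso} this is
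\[
O\big(\kappa r^2R^{-2}\langle a_-\rangle_r+r^2RD\big),
\]
which is negligible.

It remains to bound $\int\psi\,\bar b\times b$. Lemmas \ref{sub} and \ref{exp} give
\[
\|b\|_{L^{4/3}(B_{2r})}\les r^{1/2}R^2A_-^\gamma,\qquad\|b\|_{L^2(B_{2r}\setminus B_r)}\les\ve^{1/2}R^{-3/4}+\kappa\La .
\]
Let $G$ solve $\Delta G=u\times\tau$ in $B_{2r}$ with zero boundary values. Then $\|\nabla G\|_{L^4}\les r^{1/2}RD$. By \eqref{dif}, $\db(b-iG_z)$ is real, so $b=F_z+iG_z$ with $F$ real. The terms containing $G$ are $O(R^4\ve A_-^\gamma+R^4\ve^2)$. They are negligible because $A_-^\gamma\le R^{-40}$. Finally, $F_{\bar z}\times F_z$ is a Jacobian and $\nabla\psi$ is supported in the annulus. Integration by parts and Poincar\'e's inequality give
\[
\Big|\int\psi\,F_{\bar z}\times F_z\Big|\les\|\nabla F\|^2_{L^2(B_{2r}\setminus B_r)},
\]
which is negligible too.

\emph{Step 4: conclusion.} Under \eqref{weak} we have shown that $\La^2|M_R'|\les\La A_-|\beta_+|$ up to a negligible error. Reflecting the target gives the same statement with the signs exchanged. Say $A_-\le A_+$, so that \eqref{weak} holds by \eqref{A}.

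If $A_+>\ve^{1/2}R^{1/4}$, then $A_-\les\ve^{1/2}R^{-1/4}L$, and $\La A_-$ is negligible. Otherwise both statements apply, and $A_+A_-\les\ve$ by \eqref{A}. The smaller of $\La A_-|\beta_+|$ and $\La A_+|\beta_-|$ is at most their geometric mean. This proves \eqref{goal}.
\end{proof}

\section{The profile of the singularity}\label{secpro}

We return to the setting of Theorem \ref{teo1}. The local energy identity shows that $\iint_{B\times(0,T)}|u_t|^2<\infty$. We use the following form of the energy identity \cite{Q,DT}. Suppose that maps into $S^2$, defined on disks exhausting $\R^2$, have bounded energy and tension tending to $0$ in $L^2_{loc}$. Then a subsequence converges in $L^2_{loc}$ to a harmonic map $H$. The energy densities converge to $e(H)+\nu$, where $\nu$ is a finite sum of atoms with masses in $4\pi\mathbb N$.

Let $t_k\uparrow T$ and $\rho_k\to0$. The dissipation $\iint|u_t|^2$ is scale invariant and tends to $0$ near time $T$. So this result applies to $u(\rho_k\,\cdot,t)$ at suitable times $t\in[t_k-\rho_k^2,t_k]$. By the local energy identity, \emph{the limit $(H,\nu)$ is the same at all times $t_k+O(\rho_k^2)$}. By $\ve$-regularity \cite{St}, the convergence is smooth away from the atoms.

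If $\la(t_k)=O(\rho_k)$, the total mass of $e(H)+\nu$ lies in $4\pi\Z$ and, by \eqref{scale} and \eqref{conc}, in $[4\pi m-2\pi,4\pi m]$. So it equals $4\pi m$. It follows that the limit is \emph{trivial}, meaning that $H$ is constant and $\nu=4\pi m\delta_0$, exactly when $\la(t_k)=o(\rho_k)$. It also follows that there are $\rho_0$ and $\Theta_0$ such that the energy in $B_{\rho_0}\setminus B_{\Theta_0\la(t)}$ is at most $\eta_0^2$ for all $t$ near $T$. We set
\[
\La(t)=\frac{\Theta_0}{\eta_0}\sup_{t\le t'<T}\la(t'),\qquad\MM(H,\nu)=\MM(H)+\int|y|^2d\nu .
\]

Let $t_0<T$ and $s>0$, with $t_0-s$ close to $T$. The \emph{window} $(t_0,s)$ is the solution $u(\sqrt s\,x,\,t_0-s+st)$. Put
\[
a(s)=\frac{\La(t_0-s)}{\sqrt s},\qquad b(s)=\inf_{c\in\R^3}\ \sup_{\substack{t_0-s\le t\le t_0+2s\\ t<T}}\ \frac1{4\pi s}\int_{B_{2\sqrt s}}|u-c|\,dx\le1 .
\]
If $a(s)$ is small, the window is $a(s)$-admissible. Indeed, if $t_0+2s<T$, some $t_1\in[2,3]$ satisfies (a). Otherwise (b) holds for every $t_1$ that corresponds to a time close enough to $T$.

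In such a window
\begin{equation}\label{kappa}
\kappa\les a(s)+b(s).
\end{equation}
To see this, view \eqref{flow} as a linear system for $u-c$ near $\partial B_1$, and for $v-c$ in $B_1$. By \eqref{regs} its coefficients are smooth and bounded for $t\ge\frac3{16}$. Interior estimates bound all derivatives of the boundary values of $v-c$ by $Cb(s)$. Also $\|v-c\|_{L^1}\les a(s)+b(s)$, since the appendix proves \eqref{w} for these times too. Linear parabolic estimates give \eqref{kappa}.

\begin{lemma}\label{decay}
There is $\alpha>0$ such that $a(s)+b(s)\le C\big(s^\alpha+\La(t_0)/\sqrt s\big)$ for all $t_0$ close to $T$ and all small $s$.
\end{lemma}

\begin{proof}
By \eqref{w} and \eqref{kappa}, for $0<\vartheta\le\frac14$,
\begin{equation}\label{d1}
b(\vartheta s)\le C\vartheta^{1/2}b(s)+C\vartheta^{-1/2}a(s).
\end{equation}
This is trivial when $a(s)$ is not small. We claim that for every $\eta>0$ there is $C_\eta$ such that, when $t_0-s$ is close enough to $T$,
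\begin{equation}\label{d2}
\La(t_0-s/2)\le\eta\sqrt s\,\big(a(s)+b(s)\big)+C_\eta\La(t_0).
\end{equation}

Otherwise there is a sequence of windows with $t_0-s\to T$ and the following properties, where $\rho=\La(t_0-s)$. We have $b(s)=O(a(s))$ and $\La(t_0)=o(\rho)$, and $\la(t_*)$ is comparable to $\rho$ for some $t_*\in[t_0-s/2,t_0]$. At scale $\rho$, the limit at $t_0$ is trivial and the limit $(H,\nu)$ at $t_*$ is not. Hence $s/\rho^2\to\infty$, that is, $a(s)\to0$. By \eqref{kappa}, $\kappa=O(a(s))$.

By \eqref{w}, the vector $n$ at $t_*$ tends to $H(\infty)$. Letting $\Theta\to\infty$ in \eqref{tail} and using \eqref{cons}, we get $\MM(H,\nu)=0$. So $H=QW(\cdot/c)$ by Lemma \ref{pos}. On the other hand, \eqref{quiet} and $|v_t|\les\kappa$ give
\[
\|u(\cdot,t_*)-u(\cdot,t_0)\|_{L^2(B_{\sqrt s})}=O(\rho).
\]
In the limit, $H$ differs from a constant by a function in $L^2(\R^2)$. This is false for $W$, which proves \eqref{d2}.

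Let $f=b+Ka$. We choose $\vartheta$ small, then $K$ large, then $\eta$ small. Since $a(\vartheta s)\le\La(t_0-s/2)/\sqrt{\vartheta s}$, estimates \eqref{d1} and \eqref{d2} give $f(\vartheta s)\le\frac12f(s)+C\La(t_0)/\sqrt s$. The lemma follows by iteration.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo1}]
Let $t_k$ be a leading sequence and $\La_k=\La(t_k)$. Along a subsequence, let $(H,\nu)$ be the limit at scale $\La_k$. It is not trivial. The limit at times close enough to $T$ is trivial, so $(T-t_k)/\La_k^2\to\infty$.

Fix a large $K$ and let $s_i=(3/2)^iK\La_k^2$. Consider the windows $(t_k+s_i,s_i)$ for all $i\ge0$ with $t_k+s_i<T$. They all start at $t_k$ and are $a_i$-admissible with $a_i=\La_k/\sqrt{s_i}$. The last one reaches arbitrarily close to $T$. Let $R_i=a_i^{-\theta}$. By \eqref{kappa} and Lemma \ref{decay}, $\kappa_i\le C(s_i^\alpha+a_i)$.

The quantity $M_\Theta$ is scale invariant, so it depends on the window only through $n$. At the time $t_k+s_i$, the vectors $n$ of the windows $i$ and $i+1$ differ by $O(a_i^{1/2})$. Indeed, by \eqref{w} both are that close to the values of $u$ on $|x|=\La_ka_i^{-1/2}$. This difference changes $M_{R_i}$ by $O(R_ia_i^{1/2})$. By \eqref{tail}, passing from $M_{R_i}$ in one window to $M_{R_{i+1}}$ in the next therefore costs $O(R_i^{-1})$. With \eqref{cons}, the total change along the chain is at most
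\[
C\sum_i\big(\kappa_i^{1/2}+R_i^{-1/8}\big)\le C\big((T-t_k)^{\alpha/2}+K^{-\theta/16}\big).
\]

We end the chain at a time where $\la=o(\La_k)$. There $M_\Theta\to0$ for each fixed $\Theta$, so the final value tends to $0$ by \eqref{tail}. We start it at $t_k+s_0$, where the limit is $(H,\nu)$, and where $n$ is in the limit within $O(K^{-1/4})$ of $H(\infty)$. Thus the initial value tends to $\MM(H,\nu)$ as $k\to\infty$ and then $K\to\infty$. We conclude that $\MM(H,\nu)=0$.

By Lemma \ref{pos}, $\nu$ is supported at the origin, and $H$ is a dilation of $QW$ since the limit is not trivial. At scale $\la(t_k)$ the limit is then $QW(\cdot/c)$, with $\nu=4\pi(m-1)\delta_0$. Finally \eqref{scale} forces $c=1$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor1} and \ref{cor2}]
Take a leading sequence. If one bubble carries all the energy, the limit of the rescaled energy densities is either atomic or absolutely continuous. By Theorem \ref{teo1}, $m=1$.

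In Corollary \ref{cor2}, a singularity at $0$ would pass the symmetry on to $QW$. Then $Q_{2\pi d/N}=QQ_{2\pi/N}Q^{-1}$, and comparing traces gives $d\equiv\pm1\pmod N$. On the sphere this argument applies at both poles. Any other singular point lies in an orbit of $N$ points, each absorbing energy at least $4\pi$.
\end{proof}

\section{Fast and winding blow-up}\label{secfast}

We prove Theorem \ref{teo2} by prescribing the bubble and solving the equation outwards from the origin. Let $\delta=T-t$, regard $\Phi_1,\Phi_2$ as functions of $t$, and put $\Phi=\Phi_1+i\Phi_2$. We look for
\[
u=\frac{1}{1+|f|^2}\begin{pmatrix}2fe^{i\vartheta}\\|f|^2-1\end{pmatrix},\qquad x=re^{i\vartheta},\quad f=f(r,t)\in\C\cup\{\infty\}.
\]
The flow becomes
\begin{equation}\label{f}
f_t=f_{rr}+\frac{f_r}r-\frac f{r^2}-\frac{2\bar f}{1+|f|^2}\Big(f_r^2-\frac{f^2}{r^2}\Big),
\end{equation}
an equation invariant under $f\mapsto1/f$. The map $Q_\omega W(x/\mu)$ corresponds to $f=re^\Phi$.

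\subsection{The inner region}
Write $f=re^{\Phi+h}$, $P=rh_r$ and $\xi=\log r+\Phi_1$. Then \eqref{f} reads
\[
rP_r-(2P+P^2)\tanh(\xi+\Re h)=r^2(\Phi_t+h_t).
\]
We insert $h=\sum_{n\ge1}r^{2n}h_n(\xi,t)$ and $P=\sum_{n\ge1}r^{2n}P_n(\xi,t)$, and solve recursively:
\[
P_n=\int_{-\infty}^\xi e^{-2n(\xi-\xi')}\frac{\cosh^2\xi}{\cosh^2\xi'}F_n\,d\xi',\qquad h_n=\int_{-\infty}^\xi e^{-2n(\xi-\xi')}P_n\,d\xi'.
\]
Here $F_1=\Phi_t$. For $n\ge2$, $F_n$ is $(\partial_t+\Phi_{1,t}\partial_\xi)h_{n-1}$ plus the coefficient of $r^{2n}$ in
\[
(2P+P^2)\tanh(\xi+\Re h)-2P\tanh\xi .
\]

We treat real and imaginary parts as separate functions and extend each to complex $\xi$ and $t$. Fix a real $t_*$ and let $\delta_*=T-t_*$. Let $\mathbb D=\{|t-t_*|<c\delta_*\}$, with $c$ so small that $\Phi_1,\Phi_2$ vary in $\mathbb D$ by at most $\Phi_1(t_*)/10$. Let
\[
\Xi=(-\infty,0]\cup\{|\Im\xi|\le\Re\xi\le2\Phi_1(t_*)\}.
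\]
We integrate along the negative axis and then along the segment from $0$. In $\Xi$, $|\cosh\xi|$ is comparable to $e^{|\Re\xi|}$, and $\tanh$ is bounded within distance $\frac12$ of $\Xi$.

Use the Nagumo norms $\|F\|_n=\sup_{\Xi\times\mathbb D}\big(1-\frac{|t-t_*|}{c\delta_*}\big)^n|F|$. They satisfy $\|FG\|_{n+n'}\les\|F\|_n\|G\|_{n'}$. Cauchy's estimate gives $\|\partial_tF\|_{n+1}\les(n+1)\delta_*^{-1}\|F\|_n$. The integral formulas give
\[
n\|h_n\|_n+\|\partial_\xi h_n\|_n\les\|P_n\|_n,\qquad\|P_1\|_1\les\delta_*^{-2a-1},\qquad\|P_n\|_n\les\|F_n\|_n\quad(n\ge2).
\]
Hence $\sum\|P_n\|_ny^n$ is majorized by the solution $\mathcal A(y)$, $\mathcal A(0)=0$, of
\[
\mathcal A=C\delta_*^{-2a-1}y\,(1+\mathcal A)+\frac{C\mathcal A^2}{1-C\mathcal A}.
\]
By the implicit function theorem, $\|P_n\|_n\le(C\delta_*^{-2a-1})^n$.

Let $r_0=\delta^{a+1}$. The coefficients do not depend on $t_*$. So the series define an exact solution $f_0$ of \eqref{f} for $r\le3r_0$, with $|h|+|rh_r|\les\delta$. The corresponding map is locally Lipschitz across $x=0$, and hence smooth there by parabolic regularity.

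Put $G_0=1/(rf_0)=r^{-2}e^{-\Phi-h}$. If $r_0(t_*)\le r\le2r_0(t_*)$ and $t\in\mathbb D$, then $\xi\in\Xi$. So for these $r$, the real and imaginary parts of $G_0$ and $\partial_rG_0$ extend holomorphically to $|t-t_*|<c\delta_*/2$, where they are $O(e^{-c\delta_*^{-a}})$.

\subsection{The outer region}
For $G=1/(rf)$, equation \eqref{f} is
\begin{equation}\label{G}
G_{rr}+\frac3rG_r=G_t+\mathcal N(G),\qquad\mathcal N(G)=\frac{2\bar G\,(2rGG_r+r^2G_r^2)}{1+r^2|G|^2}.
\end{equation}
Take $\chi$ of Gevrey order $\gamma_0>1$, with $\gamma_1:=\gamma_0+1/a<2$. Let $\tilde G=\chi(r/r_0)G_0$ and
\[
E=\tilde G_t+\mathcal N(\tilde G)-\tilde G_{rr}-3\tilde G_r/r .
\]
The error $E$ is supported in $r_0\le r\le2r_0$. By Cauchy's estimates, each of the functions $F=\tilde G,\tilde G_r,E$ satisfies for $r\ge r_0$
\begin{equation}\label{gev}
|\partial_t^kF|\le C(C/\delta)^kk!^{\gamma_0}e^{-2c_1\delta^{-a}}\le C^{k+1}k!^{\gamma_1}e^{-c_1\delta^{-a}},\qquad c_1>0 .
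\end{equation}
We look for $G=\tilde G+G_1$, where $G_1=\int_0^r\Pi$ and $\Pi=0$ for $r\le r_0$. Then \eqref{G} becomes
\begin{equation}\label{fix}
\Pi=\int_0^r\Big(\frac\rho r\Big)^3\big(\partial_tG_1+\mathcal N(\tilde G+G_1)-\mathcal N(\tilde G)+E\big)\,d\rho .
\end{equation}

Let $\varphi(r)=\sum_{j\ge0}(r/2)^j(j+1)^{-2}$ be the majorant of Lax. The Taylor coefficients of $\varphi^2$ are at most $C$ times those of $\varphi$. For functions on $[0,1]\times[0,T)$ whose time derivatives are all continuous, set
\[
\|\Pi\|=\sup_{k\ge0,\ r\ge r_0,\ t}\ e^{\frac{c_1}2\delta^{-a}}\,\frac{4^k|\partial_t^k\Pi(r,t)|}{\varphi^{(2k)}(r)} .
\]
Since $\binom kj\le\binom{2k}{2j}$, Leibniz' rule gives $\|\Pi\Pi'\|\les\|\Pi\|\|\Pi'\|$. On functions that vanish for $r\le r_0$, integration in $r$ is bounded in this norm. Two integrations turn $\varphi^{(2k+2)}$ into at most $\varphi^{(2k)}$. So the term with $\partial_tG_1$ in \eqref{fix} defines an operator of norm at most $\frac14$.

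By \eqref{gev} and $\gamma_1<2$, the norms of $\tilde G$, $\tilde G_r$ and $E$ tend to $0$ with $T$. The nonlinearity is analytic and vanishes to third order. The contraction mapping principle therefore solves \eqref{fix}, with $\|\Pi\|\to0$ as $T\to0$.

The resulting solution equals $f_0$ for $r\le r_0$. For $r\ge r_0$, the functions $G$, $G_r$ and all their time derivatives are $O(e^{-\frac{c_1}2\delta^{-a}})$. By \eqref{G}, the same holds for all derivatives when $r$ stays away from $0$. This gives the assertions on smoothness and boundary values. For $r\ge r_0$, both $u$ and $Q_\omega W(x/\mu)$ tend to $\mathbf e_3$ in $C^1$. For $r\le r_0$, their difference and $r$ times its gradient are $O(\delta/\cosh\xi)$. The proof of Theorem \ref{teo2} is complete. \qed

\appendix

\section{The outer solution}

We prove Proposition \ref{outer}. Here constants are independent of $\eta_0$. Let $\La_0=10\eta_0\La$ and $s=t-\frac18$.

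By $\ve$-regularity \cite{St}, $|\nabla^ku|\les\eta_0|x|^{-k}$ for $\La_0/5\le|x|\le\frac32$ and $t\ge\frac1{16}$. At $s=0$ we keep $u$ for $|x|\ge\La_0/2$ and interpolate to a constant in $B_{\La_0/4}$. This gives a map with energy $O(\eta_0^2)$ and the same derivative bounds. Let $v$ solve \eqref{flow} in $B_1$ with this initial map and the boundary values of $u$.

Let $g$ be $u_t$ times a cut-off supported near $\partial B_1$. The boundary term in the energy identity for $v$ is $\int\Delta v\cdot g+\nabla v\cdot\nabla g$, and $|g|+|\nabla g|\les\eta_0$. By Gronwall's lemma, the energy of $v$ and $\iint|v_t|^2$ remain $O(\eta_0^2)$. The small energy theory in the interior and at the boundary \cite{St,C} shows that $v$ exists up to $t_1$. So for $k\ge1$
\begin{equation}\label{regs}
|\nabla^ku|\les\eta_0|x|^{-k}\quad(|x|\ge\La_0/5),\qquad|\nabla^kv|\les\eta_0(|x|+\sqrt s)^{-k}.
\end{equation}

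Let $K=\La_0+\sup_t\|w\|_{L^{2,\infty}}$. The difference $w$ solves
\[
\sigma w_t-\Delta w=\big((\nabla u+\nabla v)\cdot\nabla w\big)u+|\nabla v|^2w .
\]
It vanishes on $\partial B_1$, and initially for $|x|\ge\La_0/2$. Local parabolic estimates at scale $|x|$ give
\begin{equation}\label{loc}
|w|\les K/|x|,\qquad|x||\nabla w|\les\min(\eta_0,K/|x|)\qquad(|x|\ge\La_0).
\end{equation}
It therefore suffices to prove $K\les\La_0$. From \eqref{loc},
\[
\|w\|_{L^4}^2\les K,\qquad\int|w||\nabla w|\les\La_0+\eta_0^{1/2}K .
\]

The field $p=v\times u$ satisfies $\sigma p_t-\Delta p=(|\nabla u|^2+|\nabla v|^2)p-2\partial_jv\times\partial_jw$. Let $\Pi$ be the projection orthogonal to $v$. Applying $\Pi$ to \eqref{noether}, we rewrite this as
\[
\sigma p_t-\Delta p=\div(F_1+F_2)+G_1+G_2,
\]
where $F_1=\Pi(w\times\nabla w)$, $F_2=-2\nabla v\times w$, $G_1=-\sigma\Pi(w\times w_t)$, and
\[
|G_2|\les|\nabla v||w||\nabla w|+(|\nabla v|^2+|\nabla^2v|)|w| .
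\]
Since $w\cdot v=-\frac12|w|^2$ and $w_t\cdot v=-w\cdot u_t$, we have $|G_1|\les|w|^2(|u_t|+|v_t|)$. Hence
\[
\|F_1\|_{L^\infty_tL^1_x}+\|G_1\|_{L^2_tL^1_x}+\sup_t\sqrt s\,\big(\|F_2\|_{L^{2,\infty}}+\|G_2\|_{L^1}\big)\les K':=\La_0+\eta_0^{1/2}K .
\]

We use Duhamel's formula and the Gaussian bounds for the Dirichlet heat kernel and its gradient. The initial value has norm $O(\La_0)$ in $L^2$. The terms $F_2$ and $G_2$ contribute $O(K')$ in $L^{2,\infty}$, since $\int_0^s(s-s')^{-1/2}s'^{-1/2}ds'=\pi$. For $F_1$ and $G_1$ we split the time integral at $s-s'=h$, in the spirit of \cite{Y}. The recent part is $O(K'h^{1/2})$ in $L^1$, and the remote part is $O(K'h^{-1/2})$ in $L^\infty$. As $h$ is arbitrary, $\|p\|_{L^{2,\infty}}\les K'$.

Finally, at a given time let $\rho$ be the largest radius at which $|w|\ge1$ somewhere, or $0$ if there is none. Outside $B_\rho$ we have $|w|\les|p|$. If $\rho\ge2\La_0$, then \eqref{loc} shows that $|p|\ge\frac12$ on a set of area comparable to $\rho^2$, so $\rho\les K'$. Altogether $K\les\La_0+\eta_0^{1/2}K$, and $K\les\La_0$ when $\eta_0$ is small. \qed

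\begin{thebibliography}{RWW}
\bibitem[BHK]{BHK} J. B. van den Berg, J. Hulshof, J. R. King, Formal asymptotics of bubbling in the harmonic map heat flow, SIAM J. Appl. Math. 63 (2003).
\bibitem[BM]{BM} H. Brezis, F. Merle, Uniform estimates and blow-up behavior for solutions of $-\Delta u=V(x)e^u$ in two dimensions, Comm. Partial Differential Equations 16 (1991).
\bibitem[C]{C} K.-C. Chang, Heat flow and boundary value problem for harmonic maps, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 6 (1989).
\bibitem[CDY]{CDY} K.-C. Chang, W.-Y. Ding, R. Ye, Finite-time blow-up of the heat flow of harmonic maps from surfaces, J. Differential Geom. 36 (1992).
\bibitem[DPW]{DPW} J. D\'avila, M. del Pino, J. Wei, Singularity formation for the two-dimensional harmonic map flow into $S^2$, Invent. Math. 219 (2020).
\bibitem[DT]{DT} W. Ding, G. Tian, Energy identity for a class of approximate harmonic maps from surfaces, Comm. Anal. Geom. 3 (1995).
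\bibitem[GGT]{GGT} M. Guan, S. Gustafson, T.-P. Tsai, Global existence and blow-up for harmonic map heat flow, J. Differential Equations 246 (2009).
\bibitem[GNT]{GNT} S. Gustafson, K. Nakanishi, T.-P. Tsai, Asymptotic stability, concentration, and oscillation in harmonic map heat-flow, Landau--Lifshitz, and Schr\"odinger maps on $\R^2$, Comm. Math. Phys. 300 (2010).
\bibitem[HLS]{HLS} Y. He, Z. Li, C. Song, Refined analysis on finite-time singularities of almost-holomorphic harmonic map flow, arXiv:2610.34132.
\bibitem[H]{H} F. H\'elein, Harmonic maps, conservation laws and moving frames, Cambridge University Press, 2002.
\bibitem[JLS]{JLS} J. Jendrej, A. Lawrie, W. Schlag, Continuous in time bubble decomposition for the harmonic map heat flow, arXiv:2304.05927.
\bibitem[JK]{JK} U. Jeong, T. Kim, Classification for the $2$-equivariant harmonic map heat flow and the radial energy-critical nonlinear heat equation in dimension $6$, arXiv:2609.27683.
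\bibitem[KM]{KM} K. Kim, F. Merle, On classification of global dynamics for energy-critical equivariant harmonic map heat flows and radial nonlinear heat equation, arXiv:2404.04247.
\bibitem[LMR]{LMR} B. Laroche, P. Martin, P. Rouchon, Motion planning for the heat equation, Internat. J. Robust Nonlinear Control 10 (2000).
\bibitem[PT]{PT} N. Papanicolaou, T. N. Tomaras, Dynamics of magnetic vortices, Nuclear Phys. B 360 (1991).
\bibitem[Q]{Q} J. Qing, On singularities of the heat flow for harmonic maps from surfaces into spheres, Comm. Anal. Geom. 3 (1995).
\bibitem[RS1]{RS1} P. Rapha\"el, R. Schweyer, Stable blowup dynamics for the 1-corotational energy critical harmonic heat flow, Comm. Pure Appl. Math. 66 (2013).
\bibitem[RS2]{RS2} P. Rapha\"el, R. Schweyer, Quantized slow blow-up dynamics for the corotational energy-critical harmonic heat flow, Anal. PDE 7 (2014).
\bibitem[RWW]{RWW} M. Rupflin, A. Waldron, S. Woodward, Topping's conjecture for solutions of harmonic map flow with isolated bubbles, arXiv:2610.13746.
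\bibitem[Sa]{Sa} D. Samuelian, Nonexistence of finite-time blow-up for the equivariant harmonic map heat flow from $B^2$ to $S^2$, arXiv:2606.24555.
\bibitem[SW]{SW} C. Song, A. Waldron, Harmonic map flow for almost-holomorphic maps, 2024.
\bibitem[Sp]{Sp} J. M. Speight, The $L^2$ geometry of spaces of harmonic maps $S^2\to S^2$ and $\R P^2\to\R P^2$, arXiv:math/0102038.
\bibitem[St]{St} M. Struwe, On the evolution of harmonic mappings of Riemannian surfaces, Comment. Math. Helv. 60 (1985).
\bibitem[T1]{T1} P. Topping, Repulsion and quantization in almost-harmonic maps, and asymptotics of the harmonic map flow, Ann. of Math. 159 (2004).
\bibitem[T2]{T2} P. Topping, Winding behaviour of finite-time singularities of the harmonic map heat flow, Math. Z. 247 (2004).
\bibitem[W1]{W1} A. Waldron, \L ojasiewicz inequalities for maps of the 2-sphere, arXiv:2312.16686.
\bibitem[W2]{W2} A. Waldron, Weighted \L ojasiewicz inequalities and regularity of harmonic map flow, arXiv:2504.07054.
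\bibitem[Y]{Y} M. Yamazaki, The Navier--Stokes equations in the weak-$L^n$ space with time-dependent external force, Math. Ann. 317 (2000).
\end{thebibliography}

\end{document}
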